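\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fq}{{\mathfrak q}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Nm}{N}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{example}{Example}

\begin{document}

\title[Modularity over solvable fields]{On the modularity of elliptic curves\\ over solvable number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 11R39; Secondary 11F41, 11F75, 11G40}

\begin{abstract}
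We prove that a Hilbert modular form of parallel weight two over a totally real field $F$ has a base change to every field contained in a solvable extension of $F$, normal or not. It follows that every elliptic curve over $\Q$ is modular over every number field with solvable Galois closure. It also follows that the twist of the $L$-function of an elliptic curve over a totally real field by a solvable Artin representation has meromorphic continuation and a functional equation. The proof identifies the local components of Rajan's solvable descent, by transporting them along Taylor--Wiles families and across a connected Hecke algebra.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real number field, let $L$ be a finite Galois extension of $F$ with solvable Galois group, and let $E$ be any field between $F$ and $L$. By a \emph{form} over $F$ we mean a cuspidal automorphic representation $\pi$ of $GL_2(\A_F)$ with central character of finite order, whose archimedean components are discrete series of weight two. Write $\sigma(\pi_v)$ for the Langlands parameter of $\pi_v$.

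Let $\Sigma$ be an isobaric automorphic representation of $GL_2(\A_E)$, and $w$ a place of $E$ above $v$. We call $\Sigma$ \emph{correct} at $w$ if $\sigma(\Sigma_w)$ is the restriction of $\sigma(\pi_v)$ to the Weil group of $E_w$. It is a \emph{base change} of $\pi$ if it is correct at every place. Our main result is the following.

\begin{theorem}\label{main}
Every form $\pi$ over $F$ has a base change to $E$. It is cuspidal unless $\pi$ is induced from a quadratic extension of $F$ contained in $E$.
\end{theorem}

Langlands \cite{L} constructed base change for cyclic extensions, and Jacquet, Piatetski-Shapiro and Shalika \cite{JPS} for non-normal cubic extensions. Dieulefait \cite{D} lifted forms over $\Q$ to all totally real fields. For a general $E$ as above, Rajan \cite{R1} proved that a twist of the base change $\pi_L$ descends to $E$. In \cite{R2} he used this descent to produce cohomology for all quaternion division algebras over $E$, extending work of Labesse and Schwermer \cite{LS}. The descent is enough for that purpose, but it is not known from its construction to be a base change. At a place which does not split in $L$, its Satake parameters are determined only up to roots of unity. One cannot appeal to Galois representations to remove the ambiguity, since none are available when $E$ is neither totally real nor CM.

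We show instead that these roots of unity are constant in a Taylor--Wiles family. This uses patching of complexes over $E$, as in \cite{CG, KT}, but no Galois representations over $E$. We then join any form to a CM form, for which base change is evident, by a chain of such families. The chain comes from the connectedness of a Hecke algebra.

The idea of propagating functoriality along families is taken from Newton and Thorne \cite{NT}, and chains of congruences were used for base change in \cite{D}. Connectedness of Hecke algebras goes back to Mazur \cite{M}, and was proposed as a route to functoriality by Dieulefait and Pacetti \cite{DP}. Our auxiliary primes are a variant of the good dihedral primes of Khare and Wintenberger \cite{KW}.

Together with \cite{BCDT} and \cite{D}, the theorem gives:

\begin{corollary}\label{modular}
An elliptic curve $A$ over $\Q$ is modular over every number field $E$ contained in a solvable extension of a totally real field. In particular $L(A/E,s)$ is entire and satisfies the expected functional equation.
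\end{corollary}

By the Jacquet--Langlands correspondence, we can now prescribe the Hecke eigenvalues of cohomology classes of the kind constructed in \cite{R2}.

\begin{corollary}
Let $D$ be a quaternion division algebra over $E$, split at exactly $s$ archimedean places. Let $A$ be a non-CM elliptic curve over $\Q$ with potentially multiplicative reduction below each finite place where $D$ ramifies. Then for some congruence level, the cohomology in degree $s$ of the locally symmetric space of $PGL_1(D)$ contains a non-zero class on which $T_w$ acts by $q_w+1-\#A(\F_{q_w})$ for almost all $w$.
\end{corollary}

For $E$ with one complex place and $D$ ramified at all real places, these classes lie in the first cohomology of compact hyperbolic three manifolds. Agol \cite{A} has proved Thurston's conjecture on the virtual first Betti number. Its congruence version for arbitrary $E$ and $D$ is not settled here, and we do not treat forms of higher weight.

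\begin{example}
The field $E=\Q(\sqrt[5]{2})$ is neither totally real nor CM. Its Galois closure has the Frobenius group of order $20$ as Galois group, so $E$ is not reached from $\Q$ by cyclic and cubic extensions. By Corollary \ref{modular}, every elliptic curve over $\Q$ is modular over $E$.
\end{example}

\section{Artin twists}

Theorem \ref{main} makes Brauer induction available for all solvable groups. Cyclic base change alone reaches the integral combinations of characters induced from linear characters of subnormal subgroups, and these do not exhaust the characters of a solvable group.

\begin{theorem}\label{artin}
Let $A$ be an elliptic curve over a totally real field $F$, and let $\rho$ be a complex representation of the absolute Galois group $G_F$ with finite solvable image. The completed $L$-function $\Lambda(A,\rho,s)$ has meromorphic continuation to $\C$, and
\[\Lambda(A,\rho,s)=\varepsilon(A,\rho,s)\,\Lambda(A,\rho^\vee,2-s).\]
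If $A$ is modular and $\rho$ is monomial, then $\Lambda(A,\rho,s)$ is entire.
\end{theorem}

\section{Proof}

A form induced from a Hecke character is called CM. Restricting the character gives its base change to any field, so Theorem \ref{main} concerns only non-CM forms.

For a prime $p$ and an isomorphism $\overline\Q_p\simeq\C$, which we suppress, let $r_\pi$ be the Galois representation of $\pi$ and $\bar r_\pi$ its semisimplified reduction. We use temperedness and local-global compatibility for forms freely. If $\pi$ is not CM, the image of $\bar r_\pi$ contains a conjugate of $SL_2(\F_p)$ for all large $p$ \cite{Di}.

For a finite place $u$, let $q_u$ be the order of the residue field and $e_u$ the absolute ramification index. The \emph{type} of $\pi$ at $u$ is the restriction of $\sigma(\pi_u)$ to inertia. The place $u$ is \emph{special} if $\pi_u$ is a twist of the Steinberg representation. We need the following case of \cite[Corollary 3.1.7]{G2}.

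\begin{lemma}\label{raise}
Let $\pi$ have no special place. Let $p>5$ be unramified in $F$ and prime to the level, with $\bar r_\pi|_{G_{F(\zeta_p)}}$ irreducible. Take finitely many places $u\nmid p$ at which $\pi$ is unramified. Suppose that at each of them either $q_u\equiv1$, or $q_u\equiv-1$ and $T_u\equiv0$, modulo $p$. Then there is a form without special places, with the same $\bar r$ and the same types elsewhere, which at each such $u$ has type $\theta\oplus\theta^{-1}$ for any given tame character $\theta$ of order $p$.
\end{lemma}

The new component is a principal series in the first case. In the second it is a dihedral supercuspidal representation.

\subsection{Descent}\label{descent}
Put $n=[L:F]$ and $H=\Gal(L/E)$. Base change along a tower of cyclic extensions, such as $L/F$ or $L/E$, exists and is correct at all places \cite{L}.

\begin{theorem}[\cite{R1}, \cite{CR}]\label{rajan}
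Let $\Pi$ be an $H$-invariant unitary cuspidal representation of $GL_2(\A_L)$. There are a cuspidal representation $\Sigma$ of $GL_2(\A_E)$ and an $H$-invariant Hecke character $\psi$ with $\Sigma_L=\Pi\otimes\psi$. The character $\psi$ is unique up to base changes of characters of $E$. For given $\psi$, the representation $\Sigma$ is unique up to twist by a character of $H$.
\end{theorem}

The invariant characters modulo those coming from $E$ form a group isomorphic to $H^2(H,\C^\times)$, and by Tate's theorem each class contains a character of finite order. So we take $\psi$ in a fixed finite set $\Psi$ of characters of finite order. They may be chosen unramified at any given finite set of places unramified in $L$. When $\Pi=\pi_L$ for a form $\pi$, the representation $\Sigma$ is cohomological for trivial coefficients, and its local conductors are bounded in terms of those of $\pi$.

Fix a finite set $V$ of finite places of $F$, unramified in $L$, whose Frobenius classes exhaust $\Gal(L/F)$. A totally real field $F_1$ is \emph{admissible} if it is obtained from $F$ by a tower of cyclic extensions and all its places above $V$ have residue degree one over $F$. Such a field is linearly disjoint from $L$.

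A form $\pi$ over $F_1$ is \emph{good} if $\pi_{LF_1}$ is cuspidal and equals $\Sigma_{LF_1}$ for some $\Sigma$ over $EF_1$ which is correct at all places above $V$. Goodness is preserved by twists of finite order. It is also preserved by $\mathrm{Aut}(\C)$, since $\Sigma$ is cohomological. Call $\pi$ \emph{regular} at a place if it is unramified there and the ratio of its Satake parameters is not an $n$-th root of unity.

\begin{lemma}\label{bc}
Let $F_2/F_1$ be a tower of cyclic extensions of admissible fields, and $\pi$ a form over $F_1$ with $\pi_{LF_2}$ cuspidal. If $\pi$ is good, so is $\pi_{F_2}$. The converse holds provided that at each place above $V$, either $\pi$ is unramified, or $\pi$ is a principal series and $\pi_{F_2}$ is regular.
\end{lemma}

\begin{proof}
The first assertion is clear. For the converse, write $\Sigma_{LF_1}=\pi_{LF_1}\otimes\psi$. By uniqueness over $F_2$, the class of $\psi$ in $H^2(H,\C^\times)$ vanishes, so we may take $\psi=1$. After twisting by a character of $H$, the representation $\Sigma_{EF_2}$ is correct above $V$.

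Let $w$ lie above $V$. Then $\sigma(\Sigma_w)$ agrees with the correct parameter over an unramified extension of degree dividing $n$, and also over a totally ramified extension. If $\pi$ is unramified, this suffices. Otherwise the correct parameter is $\mu_1\oplus\mu_2$, and by regularity $\mu_1\neq\mu_2$ over the compositum of the two extensions. The first agreement gives $\sigma(\Sigma_w)=\mu_1\eta_1\oplus\mu_2\eta_2$ with $\eta_i$ unramified and trivial over the first extension. The second gives $\eta_i=1$.
\end{proof}

\subsection{Specialisation}
Limits over $N$ are taken along a fixed non-principal ultrafilter. Let $\cO$ be the ring of integers of a sufficiently large finite extension of $\Q_p$. Put
\[\Lambda=\cO[[\Z_p^h]],\qquad \Lambda_N=\cO[(\Z/p^N)^h],\]
and let $\overline\Lambda$ be the integral closure of $\Lambda$ in an algebraic closure of its field of fractions.

An \emph{arithmetic point} is a $\overline\Z_p$-algebra homomorphism $z:\overline\Lambda\to\overline\Z_p$ whose restriction to $\Z_p^h$ is a character $\chi_z$ of finite order. These points are Zariski dense, since every non-zero element of $\overline\Lambda$ divides a non-zero element of $\Lambda$. As $\overline\Lambda$ is a domain, a finite union of non-dense sets is not dense.

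Let $U$ be a neat level for $GL_2$ over $E$. Let $C$ be the cochain complex, with coefficients in $\cO$, of the manifold
\[X_U=GL_2(E)\backslash GL_2(\A_E)/UK_\infty^\circ\R_{>0}.\]
Let $\T$ be the spherical Hecke algebra over $\cO$ at the places where $U$ is maximal. Every system of eigenvalues in $H^*(C)\otimes\overline\Q_p$ belongs to an isobaric automorphic representation \cite{H}.

\begin{lemma}\label{special}
Let $C_N$ be perfect complexes of $\Lambda_N$-modules, on which each element of $\T$ acts in the derived category for large $N$. Let $\lambda:\T\to\overline\Lambda$ be a homomorphism and $x$ an arithmetic point. Suppose that:
\begin{enumerate}
\item $C_N\otimes\chi_x$ is a $\T$-equivariant retract of $C^{\oplus b}$, with $b$ independent of $N$;
\item for each $T\in\T$ there is a dense set of arithmetic points $z$ such that $z\lambda(T)$ is a limit of eigenvalues of $T$ on $H^*(C_N\otimes\chi_z)[1/p]$.
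\end{enumerate}
Then $x\circ\lambda$ occurs in $H^*(C)\otimes\overline\Q_p$.
\end{lemma}

\begin{proof}
Take minimal free models of the $C_N$. By (1) their ranks are bounded. Fix $T$ and represent it by chain maps. The matrices converge, giving a finite free complex $C_\infty$ over $\Lambda$ with an endomorphism $T$.

The pairs $(\chi,c)$ for which the cone of $T-c$ on $C_\infty\otimes\chi$ is not exact form a closed subset $Y$ of $\mathrm{Spec}\,\Lambda[1/p][X]$. Exactness is also an open condition in the $p$-adic topology. So by (2), $(\chi_z,z\lambda(T))\in Y$ for a dense set of $z$, and hence for $z=x$.

The maps and homotopies in (1) also converge, so $C_\infty\otimes\chi_x$ is a $T$-equivariant retract of $C^{\oplus b}$. Thus $x\lambda(T)$ is an eigenvalue of $T$ on $H^*(C)[1/p]$. This holds for all $T$. There are finitely many systems of eigenvalues in $H^*(C)[1/p]$, and some $T$ separates $x\circ\lambda$ from all those different from it.
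\end{proof}

\subsection{Congruences}
Call a residual representation $\bar r$ over an admissible field $F_1$ \emph{large} if one of the following holds.
\begin{enumerate}
\item[(L1)] Its projective image contains $PSL_2(\F_{p^a})$ with $p^a>2n+5$.
\item[(L2)] We have $p>n+5$, and $\bar r$ is irreducible over $LF_1(\zeta_p)$.
\end{enumerate}
In both cases $\bar r$ is irreducible over $LF_1$. We state the result of the Taylor--Wiles--Kisin construction in the form we need.

\begin{proposition}\label{patch}
Let $[F:\Q]$ be even. Let $\pi,\pi'$ be everywhere unramified forms with the same central character and the same large residual representation $\bar r$. Suppose that at each $u\mid p$, either $e_u<p-1$, or $\bar r|_{G_{F_u}}$ is trivial and both forms are non-ordinary. Then there exist:
\begin{itemize}
\item a finite set $S$ of places, disjoint from $V$;
\item sets $Q_N$ of $h$ places $\fq$ with $q_\fq\equiv1\pmod{p^N}$, together with a surjection $\prod_{Q_N}\cO_\fq^\times\to(\Z/p^N)^h$ and an ordering $\alpha_\fq,\beta_\fq$ of the Frobenius eigenvalues of $\bar r$;
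\item a homomorphism $a$ from the spherical Hecke algebra outside $S$ to $\overline\Lambda$;
\end{itemize}
with the following properties.
\begin{enumerate}
\item At every place of $L$ above $Q_N$, Frobenius has distinct eigenvalues in $\bar r$.
\item For each arithmetic point $z$, the system $z\circ a$ is the limit of those of forms $\pi_{z,N}$. These have residual representation $\bar r$ and the given central character. They are unramified outside $S\cup Q_N$ and have bounded conductor at $S$. At $\fq\in Q_N$ they are principal series, whose two characters lift $\alpha_\fq,\beta_\fq$ and equal $\chi_z,\chi_z^{-1}$ on units.
\item There is an arithmetic point $x$ with $\chi_x=1$ giving the system of $\pi$. There is an arithmetic point $x'$ giving the limit of the systems of $\pi'\otimes\nu_N$. Here $\nu_N$ is unramified outside $Q_N$, equals $\chi_{x'}$ on units at $Q_N$, has order at most two, and is trivial if $p$ is odd.
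\end{enumerate}
\end{proposition}

\begin{proof}
The construction is in \cite[\S3]{K1} for odd $p$, and in \cite[\S3]{K2} and \cite[II, \S9]{KW} for $p=2$; see also \cite[II, \S2]{NT}. We explain how to read off the statement.

Patching forms on the definite quaternion algebra gives a finite free $\Lambda$-module $M$ and an action of a ring $R_\infty$ on $M[[y]]$, where $y$ denotes the framing variables. The ring $R_\infty[1/p]$ is regular. The support of $M[[y]][1/p]$ is a union of its components, each finite and dominant over $\Lambda[[y]][1/p]$. We include the Hecke operators in the patching data. They act through $R_\infty[1/p]$, since $T_u$ is the trace of Frobenius, or of crystalline Frobenius if $u\mid p$ \cite{K3}.

At each $u\mid p$ the two forms lie on the same component of the Barsotti--Tate lifting ring. For $e_u<p-1$ this follows from Raynaud's uniqueness of finite flat models and \cite[\S2.4]{K1}. Otherwise it is the connectedness of the non-ordinary locus \cite{K1,G1,K2}. So for odd $p$ the forms give points of one component of $R_\infty[1/p]$. For $p=2$ the components over the given local ones are permuted transitively by the twists in (3), and the same holds after twisting $\pi'$.

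This component has a rational smooth point, so it is geometrically irreducible. The image of the Hecke algebra over $\Lambda$ in its coordinate ring is a domain, finite over $\Lambda$ and containing it. Embedding this domain in $\overline\Lambda$ gives $a$ and (3). Property (2) holds because $M\otimes\chi_z$ is a limit of spaces of forms of bounded dimension.

It remains to arrange (1). In case (L1), the Frobenius of a Taylor--Wiles prime can be prescribed to be any regular semisimple element of $SL_2(\F_{p^a})$, since each non-zero submodule of the adjoint representation has non-zero image in its coinvariants. Choose one whose eigenvalue ratio has order greater than $n$, as in \cite[II, \S2]{NT}. In case (L2), restriction to $G_L$ is injective on Galois cohomology. The usual argument applied to $G_L$ then gives primes which split completely in $L$.
\end{proof}

Until the end of \S\ref{chain}, fix an odd prime $\ell\nmid n$. Assume that the places of $V$ are unramified over $\Q$ and have residue characteristic $\equiv1\pmod\ell$. A form over a field split at $V$ is \emph{marked} if at each place above $V$ it has type $\theta\oplus\theta^{-1}$ with $\theta$ of order $\ell$.

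\begin{proposition}\label{link}
Let $\pi,\pi'$ be forms without special places, over an admissible field split at $V$, with the same large residual representation. Suppose that $\pi$ is marked, and that $\pi'$ is marked or unramified above $V$. Suppose that at each place above $p$ one of the following holds:
\begin{enumerate}
\item[(a)] both parameters have finite projective image;
\item[(b)] both forms become unramified over one extension of absolute ramification index less than $p-1$.
\end{enumerate}
If $\pi$ is good, then $\pi'$ is good.
\end{proposition}

\begin{proof}
\emph{Reduction.} A marked form becomes unramified over each totally ramified cyclic extension of degree $\ell$ of a completion above $V$. There are $\ell$ such extensions, and the form is regular over all but at most one. Choose one over which the marked forms are regular. Its ramification index $\ell$ is less than the residue characteristic minus one.

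Make a solvable totally real base change with these completions above $V$, such that both forms become unramified everywhere, $e_u<p-1$ in case (b), and $\bar r$ is locally trivial in case (a). In case (a) both forms are non-ordinary. We can keep the degree even and $\bar r$ large \cite[Lemma 4.1.2]{CHT}.

The ratio of the central characters is now unramified and of $p$-power order. It has a square root of $p$-power order which is unramified above $p$ and $V$. Indeed, for $p=2$ the obstruction lies in the Brauer group and vanishes locally, and a root can be adjusted by a quadratic character. Twist $\pi'$ by this root, and remove its ramification by a further base change split above $p$ and $V$.

By Lemma \ref{bc} we may rename the fields $F,E,L$, and assume that Proposition \ref{patch} applies and that $\pi$ is regular at $V$.

\emph{The descents.} Apply Theorem \ref{rajan} to each $\pi_{z,N}$, obtaining $\Sigma_{z,N}$ and a character in $\Psi$. We take $\Psi$ unramified above $V$. Choose a neat level $U$, maximal above $V$, such that all $\Sigma_{z,N}$ have $U$-fixed vectors away from $Q_N$. Let $U$ be non-maximal above $S$ and wherever $L$ or $\Psi$ ramifies.

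Let $w$ be a place where $U$ is maximal, with $w'\mid w\mid u$ places of $L,E,F$, and put $f=f(w/u)$. Let $\alpha_u,\beta_u\in\overline\Lambda$ be the roots of the Hecke polynomial of $a$ at $u$. For each $z$, the Hecke polynomials of $\Sigma_{z,N}$ at $w$ converge to a polynomial whose roots are the values at $z$ of
\begin{equation}\label{roots}
\zeta_w\alpha_u^f,\quad \zeta'_w\beta_u^f,\qquad\text{where }\ \zeta_w^{f(w'/w)}=(\zeta'_w)^{f(w'/w)}=\psi(w').
\end{equation}
Here $\psi\in\Psi$ and the roots of unity $\zeta_w,\zeta_w'$ depend on $z$. There are finitely many choices for $\psi$ and for each $w$. By compactness there is one choice of $\psi$ and of all the $\zeta_w,\zeta_w'$ such that, for any finite set of $w$, it is realised on a dense set of $z$. With this choice, \eqref{roots} defines $\lambda:\T\to\overline\Lambda$.

\emph{The complexes.} Let $U_0(Q_N)\subset U$ be the subgroup which is Iwahori at the places $w$ above $Q_N$. Sending a matrix with diagonal entries $a,d$ to $\Nm_{E/F}(a/d)$ defines a $\Lambda_N$-local system on $X_{U_0(Q_N)}$. Its cochain complex carries commuting operators $U_{w,1},U_{w,2}$ attached to $\diag(\varpi_w,1)$ and $\diag(\varpi_w,\varpi_w)$.

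By Proposition \ref{patch}(1), the two characters of $\pi_{z,N}$ at $\fq$ stay distinct over $L$. So $\Sigma_{z,N,w}$ is a principal series whose characters are the correct ones times unramified characters of bounded order. Hence $\Sigma_{z,N}$ contributes to the cohomology with coefficients in $\chi_z$. It does so in a summand on which $(U_{w,1},U_{w,2})$ has residual eigenvalues $(\alpha_w,\alpha_w\beta_w)$, with $\alpha_w\neq\beta_w$ for all $w$. The number of systems $(\alpha_w,\beta_w)_w$ which can arise is bounded independently of $N$. Let $C_N$ be the sum of the corresponding summands. Then condition (2) of Lemma \ref{special} holds.

Let $\epsilon$ be the idempotent of one summand, and take trivial coefficients. Since $q_w\equiv1$, the Iwahori--Hecke algebra modulo $p$ is the group algebra of $\Z^2\rtimes S_2$. Corestriction to level $U$ followed by restriction is $\prod_w(1+s_w)$, and $s_w$ exchanges the eigenvalues $\alpha_w\ne\beta_w$. So $\epsilon\circ\mathrm{res}\circ\mathrm{cores}\circ\epsilon$ is the identity on the residual cohomology of the summand, and is therefore an automorphism of the summand. This gives condition (1) at $x$.

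Multiplication by $\nu_N\circ\Nm_{E/F}\circ\det$ identifies $C_N\otimes\chi_{x'}$ with $C_N\otimes1$ and twists the Hecke action by $\nu_N$. So the lemma also applies at $x'$, after twisting the action of $\T$ by $\nu_N$ and twisting $\lambda$ by the limit of the $\nu_N$.

\emph{Conclusion.} We obtain automorphic representations $\Sigma$ and $\Sigma'$ over $E$. Their Hecke polynomials have the roots \eqref{roots}, formed with $\pi$ and $\pi'$ respectively, and with \emph{the same} $\zeta_w,\zeta'_w$. Thus $\Sigma_L=\pi_L\otimes\psi$ and $\Sigma'_L=\pi'_L\otimes\psi$, and both are cuspidal.

Since $\pi$ is good, Theorem \ref{rajan} gives a character $\omega$ with $\omega_L=\psi$ such that $\Sigma\otimes\omega^{-1}$ is correct above $V$. At such a place, with $\alpha,\beta$ the roots for $\pi$,
\[\{\zeta_w\alpha^f,\zeta'_w\beta^f\}=\{\omega(w)\alpha^f,\omega(w)\beta^f\}.\]
If $\zeta_w\alpha^f=\omega(w)\beta^f$, then raising to the power $f(w'/w)$ contradicts regularity. So $\zeta_w=\zeta_w'=\omega(w)$. Therefore $\Sigma'\otimes\omega^{-1}$ is correct above $V$, and $\pi'$ is good.
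\end{proof}

\subsection{Connectedness}
In this subsection $F_1$ is admissible and split at $V$, and all forms are marked and have no special place. Two forms are \emph{equivalent} if they are joined by a chain of Galois conjugations, base changes split at $V$ to fields linearly disjoint from $L$, and congruences as in Proposition \ref{link}. If one of two equivalent forms is good, so is the other. Here Lemma \ref{bc} applies to a base change split at $V$ with no regularity condition, because the completions above $V$ do not change. Lemma \ref{raise} produces an equivalent form whenever $\bar r$ is large.

\begin{lemma}\label{aux}
Let $\pi$ be a non-CM form over $F_1$. Let $\pi'$ be either $\pi$, or a CM form with $\pi'_{LF_1}$ cuspidal. Let $S$ be a sufficiently large finite set of places. There are places $\fq_1,\fq_2\notin S$ and primes $t_1,t_2$ with the following properties.
\begin{enumerate}
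\item Both forms are equivalent to forms over $F_1$ with unchanged types away from $\fq_1,\fq_2$, and with a common supercuspidal type $\theta_i\oplus\theta_i^{-1}$ at $\fq_i$, where $\theta_i$ has order $t_i$.
\item Each $\fq_i$ splits in every quadratic extension unramified outside $S$.
\item Let a form be unramified outside $S\cup\{\fq_1,\fq_2\}$ and have such types at $\fq_1,\fq_2$. Then all its residual representations, for all $p$, satisfy {\rm(L1)}.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ contain the archimedean places, those above $6$, and those where $F_1/\Q$ or one of the forms ramifies. Let $M$ be the compositum of the quadratic extensions unramified outside $S$. Take a large prime $t=t_1$, split completely in $LM$ and in the coefficient fields.

Both residual representations modulo $t$ are large. For a CM form with CM field $K$, the ratio of the two characters of $G_K$ is the cyclotomic character on inertia at one place above $t$, and its inverse at the conjugate place. This gives (L2).

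We claim that some $g\in G_M$ has cyclotomic character $-1$ and trace zero in both representations. Each coset of $PSL_2(\F_t)$ in $PGL_2(\F_t)$ contains an involution. If $\pi'$ is CM, take $g$ in inertia at $t$ with cyclotomic character $-1$, and correct it by an element of the perfect group $SL_2(\F_t)$ in the image for $\pi$. If both forms are non-CM, Goursat's lemma shows that either the two projective representations agree, or they are independent on the commutator subgroup of $G_M$. The claim follows in all cases.

Choose $\fq_1$ with Frobenius $g$, of large residue characteristic, and apply Lemma \ref{raise}. Both new forms are non-CM. Indeed, a CM field would be inert at $\fq_1$, and would have to be the CM field of $\pi'$, which is split there. Repeat with $S\cup\{\fq_1\}$ to get $t_2$ and $\fq_2$, so that $t_1,t_2$ and the two residue characteristics are distinct. This gives (1) and (2).

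For (3), choose $i$ such that $p$ is neither $t_i$ nor the residue characteristic of $\fq_i$, and let $j$ be the other index. The projective image at $\fq_i$ is dihedral of order $2t_i$. By Dickson's theorem, either (L1) holds or the global projective image is dihedral.

In the latter case its cyclic subgroup of index two defines a quadratic extension $F_1(\sqrt y)$, inert at $\fq_i$. This extension is unramified outside $S\cup\{\fq_j\}$. To see this at a place above $p$ outside this set, note that $\bar r$ is finite flat there, with $e=1$ and $p\geq5$. So the ratio of its tame inertial characters has order greater than two.

If $i=2$, this contradicts the choice of $\fq_2$. Let $i=1$. By (2) and class field theory, there is an $x\in F_1^\times$ which is a square at $S$ and has odd valuation at $\fq_1$ only. By the choice of $\fq_2$, it is a square at $\fq_2$. The Hilbert symbol $(x,y)$ is then $-1$ at $\fq_1$ and $1$ elsewhere, which is impossible.
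\end{proof}

Given $F_1$, fix in advance a place $u_0$ where the forms are unramified. Consider the quadratic extensions generated by an element $b$ whose norm is a totally positive unit, with $\mathrm{tr}\,b\in u_0^{-1}$ and $(\mathrm{tr}\,b)^2/\Nm b$ in $[0,4]$ at every real place. There are finitely many of them. We always take $S$ so large that they are unramified outside $S$.

Let $B$ be the totally definite quaternion algebra over $F_1$ ramified at $\fq_2$, and also at $\fq_1$ if parity requires it. By (2), none of these extensions embeds in $B$. Let $U$ be the unit group of a maximal order in $\widehat B$, and put $X=B^\times\backslash\widehat B^\times/U$. It follows that all stabilisers $B^\times\cap gUg^{-1}$ are central. It also follows that the $q_{u_0}+1$ neighbours of a point under $T_{u_0}$ are distinct points of $X$.

Call a place $u\mid p$ \emph{tidy} for $\pi$ if $\pi_u$ is a dihedral supercuspidal representation, or becomes unramified over an extension of absolute ramification index less than $p-1$. This depends only on the type. Almost all places are tidy, and so are those above $V$.

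\begin{lemma}\label{connected}
Let $\pi,\pi'$ be the forms produced by Lemma \ref{aux}. If they have the same types and all finite places are tidy, they are equivalent.
\end{lemma}

\begin{proof}
By \cite{He} there is an irreducible representation of $U$ whose occurrence characterises, among forms without special places, those with the given types. It does not occur in forms with a special place. Let $W$ be the irreducible rational representation containing it. Choose an invariant lattice $W_\Z$ and an invariant positive definite inner product.

The $U$-equivariant functions $B^\times\backslash\widehat B^\times\to W_\Z$ form a lattice
\[M=\bigoplus_{x\in X}M_x,\qquad M_x\simeq W_\Z,\]
and the sum is orthogonal. Let $\T_M$ be the ring generated by the spherical Hecke operators at the unramified places. Its minimal primes are the Galois orbits of the forms with the given types.

Two orbits meeting at a maximal ideal contain forms satisfying the hypotheses of Proposition \ref{link}, by tidiness and Lemma \ref{aux}(3). So it suffices to show that $\T_M$ has no idempotent $e\ne0,1$.

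The ring $\T_M$ is commutative and stable under adjoints, so $M=eM\oplus(1-e)M$ is an orthogonal sum. Call a vector indecomposable if it is not a sum of two non-zero orthogonal lattice vectors. Such a vector lies in one $M_x$, and in $eM$ or $(1-e)M$. These vectors generate each $M_x$, so $e$ preserves each $M_x$. Thus $(e\phi)(g)=e(g)\phi(g)$ for a function $e(g)$ with values in $\mathrm{End}\,W$.

The operator $e$ commutes with $T_{u_0}$, and neighbours are distinct. So $e(g)$ is right invariant under $GL_2(F_{1,u_0})$. By strong approximation it depends only on the reduced norm of $g$. Write it as a finite sum $\sum_\chi\chi(\Nm g)e_\chi$ over Hecke characters $\chi$.

The term indexed by $\chi$ carries the eigenspace of a form to that of its twist by $\chi$. But $e$ preserves each eigenspace, and no form here has a self-twist, by Lemma \ref{aux}(3). So $e_\chi=0$ for $\chi\neq1$. Hence $e$ is a constant idempotent commuting with $U$. As $W$ is irreducible, $e$ is $0$ or $1$.
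\end{proof}

\subsection{Joining a form to a CM form}\label{chain}

\begin{lemma}\label{tidy}
A marked non-CM form without special places is equivalent to a non-CM form for which all finite places are tidy.
\end{lemma}

\begin{proof}
We reduce the number of untidy places. First apply Lemma \ref{aux}, which does not change this number. Call the resulting form $\pi$.

\emph{Case 1: the parameter at some untidy place $u$ has infinite projective image.} Over an abelian extension of $F_{1,u}$, the form becomes unramified, with residue cardinality $q$ and Satake ratio $\gamma$ of infinite order. Since $|\gamma|=1$, the algebraic numbers $q$ and $\gamma$ are multiplicatively independent.

By Kummer theory, the Galois group over $\Q(\gamma)$ of their $2$-power roots is open in $\Z_2^2\rtimes\Z_2^\times$. So it contains $((2^c,2^c),1+2^{c'})$ for some $c'>c$. Take a prime whose Frobenius is close to this element. Modulo that prime, the orders of $q$ and $\gamma$ have the same $2$-part $2^{c'-c}$, so $q^j\equiv\gamma^j\equiv-1$ for some $j$. We may take its residue characteristic $t$ as large as we like. Pass further to the unramified extension of degree $j$.

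Realise this local tower by a tower of totally real cyclic extensions of prime degree, of total degree $d$ say. By the Grunwald--Wang theorem we may require each step to be non-split at all untidy places. We also require it to be split at the places above $t$, and at the tidy places which are ramified for $\pi$, ramified over $\Q$, or of residue characteristic at most $d+1$. No new untidy place appears. Lemma \ref{raise} modulo $t$ now makes the place above $u$ tidy.

\emph{Case 2: all untidy places have finite projective image.} Let $p$ lie below one of them. For each untidy $u\mid p$, let $T\subset GL_2(\cO_u)$ be the unit group of the unramified quadratic extension. Choose an eigenvector for $T$ in $\pi_u$. For large $a$ it transforms under $J=T(1+\varpi^aM_2(\cO_u))$ by a character $\theta_0$.

Choose a character $\theta_1$ of $T$, of $p$-power order and trivial on $\cO_u^\times$, whose quotient by its conjugate has conductor $2a$. It extends to a character of $J$ of $p$-power order. The extension can be chosen so that any irreducible representation containing $\theta_0\theta_1$ is a dihedral supercuspidal \cite[\S19]{BH}.

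Consider the spaces of forms on $B$ with the characters $\theta_0$, respectively $\theta_0\theta_1$, at these places, and the types of $\pi$ elsewhere. Stabilisers are central, so the two spaces have isomorphic reductions modulo $p$. By the Deligne--Serre lemma, there is a form congruent to $\pi$ which is tidy at all places above $p$ and has the same types elsewhere. The residual representation is large by Lemma \ref{aux}(3), and each place above $p$ satisfies (a) or (b) of Proposition \ref{link}. So the two forms are equivalent.
\end{proof}

\begin{proposition}\label{allgood}
Every marked non-CM form without special places is good.
\end{proposition}

\begin{proof}
By Lemma \ref{tidy}, assume that all finite places are tidy for the form $\pi$ over $F_1$. Let $\omega$ be its central character. Let $S$ contain the places ramified for $\pi$, those ramified over $\Q$, and those above $30$. At $u\in S$ the parameter is induced from a character $\theta_u$ of a quadratic \'etale algebra $K_u$.

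Choose a CM quadratic extension $K/F_1$ with these completions and no roots of unity other than $\pm1$. Take it ramified at some place outside $S$, and inert at a place $u_1\notin S$ which splits completely in $LF_1$. Let $\epsilon$ be its quadratic character.

Define a character of $K_\infty^\times\A_{F_1}^\times\widehat\cO_K^\times$ as follows. It is $\omega\epsilon$ on $\A_{F_1}^\times$, and $z/|z|$ at each complex place. On local units it is $\theta_u$ for $u\in S$, the quadratic residue character at the other ramified places of $K$, and trivial elsewhere. These prescriptions are compatible.

If $x\in K^\times$ lies in this group, then $x/\bar x$ is a root of unity congruent to $1$ at an odd ramified place, so $x\in F_1$. Hence the character extends to a Hecke character of $K$. Its induction $\pi'$ is a form with the same types as $\pi$, except for tame types of order four at the ramified places of $K$ outside $S$.

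Remove these by two successive real quadratic extensions, split at $S$ and at $u_1$. All places remain tidy. Because of $u_1$, the base change of $\pi'$ to the compositum with $L$ is cuspidal, so $\pi'$ is good. By Lemmas \ref{aux} and \ref{connected}, $\pi$ is equivalent to $\pi'$.
\end{proof}

Call a set of rational primes \emph{thin} if $\sum p^{-\delta}$ over the set converges for every $\delta>0$.

\begin{proposition}\label{thin}
Let $\pi$ be a non-CM form over $F$ without special places. There is a cuspidal $\Sigma$ over $E$, with $\Sigma_L=\pi_L$, which is correct at all places not lying above a certain thin set of primes.
\end{proposition}

\begin{proof}
Discard the primes ramified in $L/\Q$ or dividing the level. Let $\ell$ be a large prime, and let $V$ be as in \S\ref{descent}, consisting of places above primes $\equiv1\pmod\ell$. Such sets exist because $L$ and $F(\zeta_\ell)$ are linearly disjoint over $F$.

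By Lemma \ref{raise}, $\pi$ is congruent modulo $\ell$ to a marked form. That form is good by Proposition \ref{allgood}, so $\pi$ is good by Proposition \ref{link}. There are only finitely many $\Sigma$ with $\Sigma_L=\pi_L$. Enlarging $V$, we find one, $\Sigma^{(\ell)}$, which is correct above all primes $\equiv1\pmod\ell$.

For two large primes $\ell,\ell'$, we have $\Sigma^{(\ell')}=\Sigma^{(\ell)}\otimes\omega$ with $\omega$ a character of $H$. Then $\omega(w)=1$ whenever $w$ lies above a prime $\equiv1\pmod{\ell\ell'}$ and $r_\pi(\mathrm{Frob}_w)$ has non-zero trace. The last condition holds on a set of density one, so $\omega=1$ by Chebotarev's theorem.

Thus one $\Sigma$ is correct above every remaining prime $p$ for which $p-1$ has a large prime factor. The other primes form a thin set.
\end{proof}

\subsection{The remaining places}
The first step below is a standard argument for strong multiplicity one; compare \cite{S}.

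\begin{proposition}\label{strong}
Let $\pi$ be a non-CM form over $F$. Suppose that for every field $E$ in a solvable extension $L$ of $F$, there is a cuspidal $\Sigma_E$ which has base change $\pi_L$ and is correct outside a thin set. Then each $\Sigma_E$ is correct everywhere.
\end{proposition}

\begin{proof}
The archimedean components are correct, since a discrete series parameter is determined by its restriction to $\C^\times$. All components are tempered, as this can be checked over $L$.

Let $\tau$ be an irreducible Artin representation of $G_E$ of dimension one or two with solvable image. It is automorphic \cite{L,T}. Put
\[R_p(E,\tau)=\prod_{w\mid p}\frac{L(s,\sigma(\Sigma_{E,w})\otimes\tau_w)}{L(s,\sigma(\pi_v)|_{E_w}\otimes\tau_w)}.\]
We show that $R_p(E,\tau)=1$.

Suppose that $\sum n_i\Ind_{E_i}^F\tau_i=0$. The denominators are inductive, so
\[R(s):=\prod_i\Lambda(s,\Sigma_{E_i}\times\tau_i)^{n_i}=\prod_p\prod_iR_p(E_i,\tau_i)^{n_i}.\]
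Only a thin set of primes contributes on the right. So $R$ has neither zeros nor poles for $\mathrm{Re}\,s>0$, and $\log R$ is bounded for $\mathrm{Re}\,s\geq1/2$. By the functional equation, $\log R$ is entire and $O(1+|s|)$. It tends to $0$ as $s\to+\infty$, so it vanishes. Hence each Euler factor of $R$ is $1$. By Brauer's theorem, $R_p(E,\tau)$ is therefore the value at $\Ind_E^F\tau$ of a homomorphism $R_p$ on the virtual Artin representations of $G_F$ with solvable image.

If a virtual representation $\rho$ vanishes on the decomposition groups above $p$, then $R_p(\rho)=1$. Indeed, by Artin's theorem a multiple of $\rho$ is an integral combination of the $\Ind(\rho|_Z)$ with $Z$ cyclic. On these $R_p$ is $1$ by its definition.

If $E$ is totally real, $\Sigma_E$ is a form with Galois representation $r_\pi|_{G_E}$, so it is correct everywhere. Thus $R_p$ is trivial on representations induced from characters of totally real solvable extensions. Every finite extension of $F_v$ is a completion of such an extension, and a character of finite order can be prescribed at the places above $p$. By Brauer's theorem for the local groups, these induced representations generate all virtual representations of the decomposition groups above $p$. Hence $R_p=1$.

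Twisting $\tau$ by a character which is trivial at $w$ and highly ramified at the other places above $p$, we get
\[L(s,\sigma(\Sigma_{E,w})\otimes\tau_w)=L(s,\sigma(\pi_v)|_{E_w}\otimes\tau_w).\]
If the correct parameter is reducible, these identities for characters $\tau$ determine it among tempered parameters. If it is irreducible, take $\tau_w$ to be an unramified twist of its dual and compare poles. Such a $\tau$ exists. In the dihedral case, induce a global character. In the tetrahedral and octahedral cases, approximate a quartic polynomial, lift the projective representation by Tate's theorem, and twist.
\end{proof}

This proves Theorem \ref{main} for forms without special places.

\subsection{Special places}
We argue by induction on the number $s\geq1$ of special places, over all totally real fields at once. By Proposition \ref{strong} and the finiteness in Theorem \ref{rajan}, it suffices to show that $\pi$ is good for every $V$ at which it is unramified.

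By Lemma \ref{bc} we may pass to an admissible field of even degree in which the special places do not split. We choose it so that $\pi$ has Iwahori-fixed vectors at the special places and is unramified elsewhere. By Proposition \ref{strong} again, it remains to find over this field a $\Sigma$ which is correct at almost all places.

Fix a special place $u\mid p$, and a continuous surjection $\kappa:\cO_u^\times\to\Z_p$. Take $h=1$. Consider $\Lambda_N$-valued forms on the totally definite quaternion algebra unramified at all finite places, with Iwahori level at the other special places. At $u$ take the level $U_0(u^{c})$, acting through $\kappa(a/d)$, with $c$ large in terms of $N$. For such $c$ this character is trivial on the stabilisers, whose elements have finite order modulo the centre. So the module of forms is free over $\Lambda_N$.

Let $M_N$ be its ordinary part for the operator $\diag(\varpi_u,1)$. With trivial coefficients, a power of this operator factors through level $U_0(u)$. So $M_N$ has bounded rank, and $\pi$ occurs in $M_N\otimes1$.

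The limit of the $M_N$ is finite free over $\Lambda$. It gives a $\overline\Lambda$-valued system of eigenvalues $a$, and a point $x$ with $\chi_x=1$ at which $a$ specialises to $\pi$. At an arithmetic point $z$ with $\chi_z^2\neq1$, the system $a$ is the limit of those of forms $\pi_{z,N}$ which are ordinary principal series at $u$. These have fewer than $s$ special places, so they have base changes to $E$.

Outside a non-dense set of $z$ these base changes are cuspidal. Otherwise $a(T_v)$ would vanish at almost all $v$ inert in some quadratic extension, and $\pi$ would be CM.

Over $E$ take the level $U_0(u^c)$, the local system given by $\kappa(\Nm_{E/F}(a/d))$, and a fixed neat level elsewhere. Let $C_N$ be the ordinary part of the cochain complex for $\diag(\varpi_u,1)$. As before, $C_N\otimes1$ is a retract of the complex of level $U_0(u)$. The base change of $\pi_{z,N}$ is correct above $u$, so it is ordinary there and occurs in $H^*(C_N\otimes\chi_z)$.

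Define $\lambda$ by \eqref{roots} with $\zeta_w=\zeta'_w=1$. Lemma \ref{special} gives an automorphic $\Sigma$ which is correct at almost all places. It is cuspidal because $\Sigma_L=\pi_L$ is. This completes the proof of Theorem \ref{main}.

\subsection{Proof of Theorem \ref{artin}}
Let $A$ be modular and $\rho=\Ind_E^F\chi$, with $\chi$ a character. Then $E$ lies in a solvable extension of $F$. By Theorem \ref{main}, $\Lambda(A,\rho,s)$ is the standard $L$-function of $\pi_E\otimes\chi$, up to a shift. It is entire and has the stated functional equation. In the non-cuspidal case it is a product of $L$-functions of Hecke characters of non-trivial infinity type, and the same holds. Brauer's theorem extends the meromorphic continuation and the functional equation to all solvable $\rho$.

In general there is a totally real Galois extension $F'/F$ such that $A$ is modular over every intermediate field $F_i$ with $F'/F_i$ solvable \cite{Ta,W}. Write $1=\sum n_i\Ind_{F_i}^F1$ with such fields. Then
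\[\Lambda(A,\rho,s)=\prod_i\Lambda(A/F_i,\rho|_{G_{F_i}},s)^{n_i},\]
and each factor has just been treated. \qed

\end{document}
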